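\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{property}[proposition]{Property}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}{Example}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\vfi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\SB}{\mathcal B}
\newcommand{\SD}{\mathcal D}
\newcommand{\SF}{\mathcal F}
\newcommand{\SW}{\mathcal W}

\title{Attractors and Time Averages\\ for Almost Every Pair of Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

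\begin{abstract}
Two diffeomorphisms of a compact boundaryless manifold are composed at random, following the tosses of a coin. We show that for almost every pair, and for every bias of the coin, there are only finitely many ergodic stationary probability measures. They give the time averages along almost every random orbit of \emph{every} point. Up to a finite period, the law of the orbit converges exponentially fast, uniformly in the initial point. The dimension is arbitrary, and we assume neither hyperbolicity nor preservation of volume.

Thus the picture conjectured by Palis, with finitely many stochastically stable attractors, holds for typical random systems as soon as the noise takes two values. In particular, such a noise leaves only finitely many attractors in the phenomena of Newhouse and Colli.

\smallskip\noindent
Key-words: random maps, stationary measures, time averages, spectral gap, prevalence.

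\begin{center}{\bf R\'esum\'e}\end{center}

Pour presque toute paire de diff\'eomorphismes d'une vari\'et\'e compacte sans bord, la marche al\'eatoire associ\'ee n'a qu'un nombre fini de mesures stationnaires ergodiques. Elles donnent les moyennes temporelles de presque toute orbite de chaque point. \`A une p\'eriode pr\`es, la convergence en loi est exponentielle.
\end{abstract}

\tableofcontents

\section{Introduction}

A diffeomorphism may have infinitely many attractors, and this is not a rare accident. Newhouse~\cite{N} found open sets of surface diffeomorphisms whose generic elements have infinitely many sinks. Colli~\cite{C} obtained infinitely many H\'enon-like attractors, and Berger~\cite{Be} showed that infinitely many sinks can persist along generic families. Palis~\cite{Pa} conjectured that, in spite of such phenomena, most systems in a measure theoretical sense have finitely many attractors, that these carry physical measures describing almost every orbit, and that they are stochastically stable.

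Finiteness is known for maps with absolutely continuous noise. It was proved by Brin and Kifer~\cite{BK} and by Ara\'ujo~\cite{A}, whose paper is our starting point, and under weaker hypotheses in~\cite{BNNT}. In these theorems a few iterates of the noise spread each point over a set of definite volume, and $M$ has room for only finitely many disjoint sets of that kind.

This mechanism disappears when the noise takes finitely many values. The law of the orbit is then atomic at all times, and the Markov operator does not regularize. Finiteness is well understood in dimension one \cite{DKN,KV,Ma}, and stationary measures have been classified for many actions on homogeneous spaces \cite{BFLM,BQ}. For nonlinear maps in higher dimension there are theorems on rigidity, absolute continuity, spectral gap and equidistribution \cite{BRH,Ch,BLOR,BEFR,DD,DDZ,BZ}. They assume hyperbolicity or expansion on average, and most of them concern conservative or nearly conservative maps. The closest to our conclusions are the essential spectral gap of DeWitt and Dolgopyat~\cite{DD} for conservative systems that are coexpanding on average, and the equidistribution theorems of B\'enard and Zhang~\cite{BZ} near the conservative regime. The introduction of~\cite{DD} proposes the study of typical random systems in the light of the conjectures of Smale and Palis.

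Here we make no assumption on the dynamics. We prove (Theorem~\ref{t1}) that \emph{almost every pair of diffeomorphisms of a compact manifold has finitely many ergodic stationary measures, which give the time averages of almost every random orbit of every point, with exponential convergence in law}. This comes from a spectral statement (Theorem~\ref{t2}): \emph{the Markov operator is quasi-compact on a space of continuous functions containing the Lipschitz ones, with a bound for its essential spectral radius that does not depend on the maps}. It follows (Theorem~\ref{t3}) that \emph{time averages are stable under any further small noise}.

``Almost every'' is meant in the sense of prevalence \cite{HSY,KH}. We start from an arbitrary pair and compose each map with a $C^\infty$ diffeomorphism close to the identity, which is drawn at random \emph{once} and then kept fixed. After that, the only noise is the coin.

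The idea of the proof is that the coin keeps sending the orbit to places it has not visited. There the fine details of the frozen perturbation have not yet been used, and they act like fresh absolutely continuous noise. Several tools are adapted from elsewhere. The cancellation of paths that use some random variable only once is the moment method for random matrices~\cite{FK}. Its combination with the absence of small subgraphs with two cycles comes from the spectral theory of random graphs \cite{Bo,MOP}. We exclude such subgraphs with Stallings' foldings~\cite{St} and an induction on close returns in the spirit of~\cite{KH}; see~\cite{KR} for a related Diophantine property of rotations. Induction on scales is a classical approach to walks in a random environment~\cite{BrK}.

Definitions, statements and examples are in section~\ref{s2}. Section~\ref{s3} summarizes the proof, which occupies sections~\ref{s4} to~\ref{s7}. Section~\ref{s8} treats stability and the phenomena of Newhouse and Colli, and section~\ref{s9} lists some open questions.

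\section{Notation, Definitions and the Main Theorems}\label{s2}

Let $M$ be a smooth compact connected boundaryless manifold of dimension $d\ge1$. We embed it in some $\mathbb R^D$ and write $\dist$ and $\vol$ for the induced Riemannian distance and normalized volume. The spaces $C^0$ and $\Lip$ of continuous and of Lipschitz functions on $M$ carry the norms
\[
\|\vfi\|_0=\sup|\vfi|,\qquad \|\vfi\|_1=\|\vfi\|_0+\Lip(\vfi).
\]
The norm of an operator from $\Lip$ to $C^0$ is written $\|\cdot\|_{1\to0}$, and from $C^0$ to $\Lip$ it is written $\|\cdot\|_{0\to1}$.

\subsection{Noise with Finitely Many Values}

Let $g_1,\dots,g_k$ be diffeomorphisms of $M$ and $p=(p_1,\dots,p_k)$ a probability vector. We give $\Delta=\{1,\dots,k\}^{\mathbb N}$ the product measure $\nu=p^{\mathbb N}$, and set $g^n_\om=g_{\om_{n-1}}\circ\dots\circ g_{\om_0}$ for $\om\in\Delta$. The \emph{Markov operator} is
\[
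P\vfi=\sum_{i=1}^kp_i\,\vfi\circ g_i,\qquad\text{so that}\qquad P^n\vfi(x)=\int\vfi(g_\om^nx)\,d\nu(\om).
\]
A probability $\mu$ on $M$ is \emph{stationary} if $\mu(P\vfi)=\mu(\vfi)$ for all $\vfi\in C^0$. It is \emph{ergodic} if it is an extreme point of the set of stationary probabilities. We call it \emph{physical} if
\begin{equation}\label{avg}
\lim_{n\to\infty}\frac1n\sum_{t=0}^{n-1}\vfi(g^t_\om x)=\mu(\vfi)\quad\text{for all }\vfi\in C^0
\end{equation}
on a set of pairs $(x,\om)$ with positive $\vol\times\nu$ measure. A closed nonempty set is \emph{minimal} if every $g_i$ sends it into itself and no smaller closed nonempty set has this property.

\subsection{Almost Every Tuple}

Fix a $C^\infty$ function $\chi:\mathbb R^D\to[0,1]$ that is supported in $(-1,1)^D$ and equals $1$ on $[-\frac12,\frac12]^D$. Let $\xi=(\xi_{i,m,z})$, for $1\le i\le k$, $m\ge1$ and $z\in\mathbb Z^D$, be independent random vectors with a common $C^1$ density supported in the unit ball of $\mathbb R^D$. We call them \emph{coefficients}, and $m$ is the \emph{scale} of $\xi_{i,m,z}$. With $\pi$ the nearest point projection onto $M$, define
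\[
\Phi_i(x)=\pi\Big(x+\eta\sum_{m\ge1}m^{-m}\sum_{z\in\mathbb Z^D}\chi(2^mx-z)\,\xi_{i,m,z}\Big).
\]
The series converges in every $C^r$ norm, uniformly in $\xi$. So there is $\eta_0>0$ such that, for $0<\eta\le\eta_0$ and all coefficients in the unit ball, $\Phi_i$ is a $C^\infty$ diffeomorphism and $\Phi_i^{\pm1}$ are $2$-Lipschitz. As $\eta\to0$, the $\Phi_i$ tend to the identity in the $C^\infty$ topology, uniformly in $\xi$.

Given \emph{any} $C^1$ diffeomorphisms $f_1,\dots,f_k$, not necessarily distinct, we put
\begin{equation}\label{tuple}
g_i=\Phi_i\circ f_i,\qquad i=1,\dots,k.
\end{equation}
Let $L\ge2$ bound the Lipschitz constants of the $g_i^{\pm1}$ for all $\xi$. The letter $C$ denotes constants that may depend on the data fixed so far, but not on scales or on numbers of iterates.

We say that the pair $(i,x)$ \emph{reads} at scale $m$ the indices in
\[
E_m(i,x)=\{(i,m,z):\ 2^mf_i(x)-z\in(-1,1)^D\}.
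\]
Its \emph{main index} is the one with $2^mf_i(x)-z\in[-\frac12,\frac12)^D$. The following facts will be used often.

\begin{property}\label{prop}
For every $m\ge2$:
\begin{enumerate}
\item Among the coefficients of scale $m$, the point $g_i(x)$ depends only on those indexed by $E_m(i,x)$. Changing them moves it by at most $Cm^{-m}$.
\item If $E_m(i,x)$ meets $E_m(i',x')$, then $i=i'$ and $\dist(x,x')\le C2^{-m}$.
\item Given all coefficients except the one with the main index, $g_i(x)$ has a density $u$ with respect to $\vol$, and $\|u\|_1\le m^{Cm}$.
\end{enumerate}
\end{property}

The first two items are clear. In the third, $g_i(x)=\pi(y+\eta m^{-m}\zeta)$ with $y$ fixed and $\zeta$ the main coefficient. The argument of $\pi$ has a density of $C^1$ norm at most $C(\eta m^{-m})^{-D-1}$, and we integrate it along the fibers of $\pi$.

\subsection{Statement of the Results}

\begin{maintheorem}\label{t1}
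Let $k\ge2$, let $f_1,\dots,f_k$ be $C^1$ diffeomorphisms of $M$ and let $0<\eta\le\eta_0$. For almost every $\xi$, the maps \eqref{tuple} have the following properties for every probability vector $p$ with positive entries.
\begin{enumerate}
\item There are finitely many ergodic stationary probabilities $\mu_1,\dots,\mu_l$, and all of them are physical. Their supports are pairwise disjoint and are exactly the minimal sets.
\item For every $x\in M$ there are pairwise disjoint measurable sets $V_1(x),\dots,V_l(x)\subset\Delta$ such that
\begin{enumerate}
\item $\nu(V_1(x)\cup\dots\cup V_l(x))=1$;
\item \eqref{avg} holds with $\mu=\mu_i$ for $\nu$-almost every $\om\in V_i(x)$;
\item $V_i(x)$ depends continuously on $x$ for the distance $\nu(A\bigtriangleup B)$;
\item $h_i(x)=\nu(V_i(x))$ is H\"older continuous and equals $1$ on $\supp\mu_i$.
\end{enumerate}
\item There are $r\ge1$, $C>0$ and $\lambda<1$ such that, for all $x\in M$, $\vfi\in\Lip$ and $n\ge0$,
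\[
\Big|\frac1r\sum_{s=0}^{r-1}P^{n+s}\vfi(x)-\sum_{i=1}^lh_i(x)\,\mu_i(\vfi)\Big|\le C\lambda^n\|\vfi\|_1 .
\]
\end{enumerate}
\end{maintheorem}

In item 3 the constants depend on $\xi$ and $p$. The constant $\theta$ in the next statement depends neither on the maps nor on $\eta$.

\begin{maintheorem}\label{t2}
There is $\theta=\theta(d,p)<1$ with the following property. In the setting of Theorem~\ref{t1}, for almost every $\xi$ and every $p$ with positive entries, there is a Banach space $\SB$, with continuous inclusions $\Lip\subset\SB\subset C^0$, on which $P$ is bounded and has essential spectral radius at most $\theta$.
\end{maintheorem}

A \emph{random $\ep$-orbit} is a sequence of random points $Y_n$ and letters $\om_n$ such that $\dist(Y_{n+1},g_{\om_n}Y_n)\le\ep$, where $\om_n$ has law $p$ and is independent of $(Y_0,\om_0,\dots,\om_{n-1},Y_n)$. This covers any additional noise of size $\ep$, and also the orbits of any tuple that is $\ep$-close to ours in the $C^0$ distance.

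\begin{maintheorem}\label{t3}
Whenever the conclusions of Theorem~\ref{t1} hold, there are $C,\alpha>0$ with the following property. For every $0<\ep<1$ and every random $\ep$-orbit, almost surely each accumulation point $\mu$ of $\frac1n\sum_{t<n}\delta_{Y_t}$ satisfies
\[
\Big|\mu(\vfi)-\sum_{i=1}^l\mu(h_i)\,\mu_i(\vfi)\Big|\le C\ep^\alpha\|\vfi\|_1\quad\text{for all }\vfi\in\Lip.
\]
\end{maintheorem}

This is stochastic stability in the global sense of \cite[section 15, question 5]{A}: time averages stay near the convex hull of the physical measures.

\begin{example}
If $f$ has infinitely many sinks, the pair $(f,f)$ has infinitely many physical measures. So some pairs must be excluded. Taking $f_1=f_2=f$ in Theorem~\ref{t1} gives random perturbations of $f$ with two values, arbitrarily small in the $C^\infty$ sense, that have finitely many.
\end{example}

\begin{example}
Suppose that $f_1$ and $f_2$ send a closed ball into two disjoint subsets of its interior, and contract it by a factor smaller than $1/3$. This is an open condition. The ball then contains a minimal Cantor set of zero volume. Hence, in contrast with~\cite{A}, the $\mu_i$ need not be absolutely continuous.
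\end{example}

\begin{remark}
There are two other differences from \cite[Theorem 1]{A}. We do not claim that the sets $V_i(x)$ are open, and our measures are physical in the sense of the skew product on $M\times\Delta$. The proof uses only that the $f_i$ are bi-Lipschitz homeomorphisms.
\end{remark}

\section{A Tour of the Proof}\label{s3}

\begin{enumerate}
\item[(1)] Almost surely, the short words in the $g_i^{\pm1}$ that nearly fix a given point lie in a cyclic group (section~\ref{s4}).
\item[(2)] Consequently a random orbit is very unlikely to be close to some other part of itself at each of many prescribed times (subsections~\ref{ssfew} and~\ref{ssiso}).
\item[(3)] Let $S_j$ average functions over sets of very small diameter $\ep_j$, and let $H_j=I-S_j$. A step taken from a place that is visited only once averages out the oscillations retained by $H_j$. Hence products of $P$'s with regularly spaced factors $H_j$ are exponentially small (subsections~\ref{ssmom} and~\ref{ssone}).
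\end{enumerate}

Step 3 holds only for a finite range of times, because there are finitely many coefficients of each scale. The ranges of successive values of $j$ overlap widely.

\begin{enumerate}
\item[(4)] By induction on $j$, the powers of a single operator $Q=P^{\ell_b}H_b$ decay exponentially for all times. Since $P^{\ell_b}-Q$ has finite rank, this gives Theorem~\ref{t2} (section~\ref{s6}).
\item[(5)] Theorem~\ref{t1} follows from the spectral decomposition of $P$ (section~\ref{s7}).
\end{enumerate}

\section{Short Relations are Rare}\label{s4}

Let $F$ be the free group on the letters $1,\dots,k$, with word length $|w|$. Let $w\mapsto g_w$ be the homomorphism that sends $i$ to $g_i$.

\begin{proposition}\label{dioph}
Almost surely, for all large $\ell$ and every $y\in M$, the elements $w\in F$ with
\[
|w|\le\ell\quad\text{and}\quad\dist(g_wy,y)\le\exp\big(-e^{(\log\ell)^3}\big)
\]
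lie in a cyclic subgroup of $F$.
\end{proposition}

\subsection{Graphs with Two Cycles}

Our graphs are finite and directed, with edges labelled by $1,\dots,k$. Loops and multiple edges are allowed. The \emph{rank} of a connected graph is the rank of its fundamental group.

A graph is \emph{folded} if no two edges with the same label have the same initial vertex or the same terminal vertex. Identifying two such edges is a \emph{fold}. Finitely many folds make any graph folded, without changing the subgroup of $F$ spelled by the closed paths at a vertex. A label preserving map defined on a folded graph is locally injective, and therefore injective on fundamental groups~\cite{St}.

\begin{definition}
A \emph{bicycle} is a connected folded graph of rank $2$ with no vertex of valence $1$. A \emph{$\delta$-realization} of a graph assigns to each vertex $u$ a point $y_u\in M$, so that $\dist(g_iy_u,y_v)\le\delta$ for every edge from $u$ to $v$ with label $i$.
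\end{definition}

Every connected folded graph of rank at least $2$ contains a bicycle. A bicycle is made of at most three arcs between branch points, so there are at most $e^{Cm}$ bicycles with at most $m$ edges.

Merging two vertices whose points are $\delta'$-close turns a $\delta$-realization into a $(\delta+2L\delta')$-realization. The vertices merged by a fold have $2L\delta$-close points. Therefore
\begin{equation}\label{folderr}
\text{folding a graph with $n$ edges multiplies $\delta$ by at most $(5L^2)^n$.}
\end{equation}

\begin{lemma}\label{embedded}
There is $C_1$ such that, almost surely, for all large $m$ the following holds. In every $m^{-C_1m}$-realization of a bicycle with at most $m$ edges, some two distinct vertices have points at distance at most $e^{-m/2}$.
\end{lemma}

\begin{proof}
Let $\delta=m^{-C_1m}$ and fix a $\delta$-dense set of at most $C\delta^{-d}$ points in $M$. Suppose that a bicycle $\Gamma$ has a $\delta$-realization contradicting the statement. Choose a spanning tree of $\Gamma$ and a root. Move the point of the root to a nearest point $x$ of the dense set, and let $(y_u)$ be the unique $0$-realization of the tree with $x$ at the root. Each point has moved by at most $e^{Cm}\delta$. So, for large $m$:
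\begin{enumerate}
\item[(a)] distinct edges of $\Gamma$ read disjoint sets of indices at scale $m$, where an edge with label $i$ leaving $u$ reads $E_m(i,y_u)$;
\item[(b)] each of the two edges outside the tree has $\dist(g_iy_u,y_v)\le e^{Cm}\delta$.
\end{enumerate}
For (a) we used Property~\ref{prop}(2), and the fact that distinct edges with the same label leave distinct vertices.

Fix $\Gamma$, the tree and $x$. For two indices $e,e'$, consider the event that (a) holds and that $e,e'$ are the main indices of the two edges outside the tree. On this event no edge of the tree reads $e$ or $e'$. If we change $\xi_e$ and $\xi_{e'}$, the same points $y_u$ still solve the equations of the tree, and the solution is unique. Hence the event, and the points $y_u$ on it, do not depend on $\xi_e,\xi_{e'}$.

Given all other coefficients, the two points $g_iy_u$ in (b) are then independent, with densities at most $m^{Cm}$. The events for different $(e,e')$ are disjoint, so (a) and (b) hold together with probability at most $m^{Cm}\delta^{2d}$. Summing over $\Gamma$ and $x$ gives $m^{Cm}\delta^d$, with $C$ independent of $C_1$. For large $C_1$ this is summable in $m$, and the Borel--Cantelli lemma applies.
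\end{proof}

\subsection{Reduction of Bicycles}

Take a bicycle $\Gamma$, merge two distinct vertices and fold. We get a folded graph $\Gamma'$ and a map $\Gamma\to\Gamma'$ that is onto, locally injective and not injective. So $\Gamma'$ has rank at least $2$ and no vertex of valence $1$.

If the rank is $2$, then $\Gamma'$ is a bicycle, which we call a \emph{reduction of the first kind}. Otherwise $\Gamma'$ contains a connected subgraph of rank $3$ without vertices of valence $1$. This subgraph is made of at most six arcs. Deleting the longest one leaves a component of rank at least $2$. So $\Gamma'$ contains a bicycle with at most $5/6$ as many edges as $\Gamma$, which we call a \emph{reduction of the second kind}.

\begin{lemma}\label{chain}
A sequence of successive reductions of a bicycle with at most $n$ edges has length at most $C(\log n)^2$.
\end{lemma}

\begin{proof}
Deleting an open edge $e$ from a bicycle $\Gamma$ leaves one or two components, each containing exactly one cycle. Let $\Theta(\Gamma,e)$ be the product, over these components, of twice the length of the cycle. Then $2\le\Theta\le4n^2$.

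Let $\Gamma\to\Gamma'$ be a reduction of the first kind, and suppose that $e$ is the only preimage of an edge $e'$. We claim that $\Theta(\Gamma,e)\ge2\Theta(\Gamma',e')$. The map $\Gamma\setminus e\to\Gamma'\setminus e'$ is onto and locally injective, so it sends each cycle onto a cycle as a covering. The claim is clear if two components have images in the same component, or if some covering has degree at least $2$. In the remaining case the map is a bijection on components and an isomorphism on their fundamental groups. A locally injective map of this kind is injective, by uniqueness of lifts of reduced paths. That is excluded, and the claim follows.

Now take $J=\lceil\log_2(4n^2)\rceil$ successive reductions of the first kind. If an edge of the last graph had a single preimage in the first, it would have a single preimage in all the graphs between. Then $\Theta$ would be halved $J$ times, which is impossible. So every edge has at least two preimages, and the number of edges has been halved.

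Thus any $J$ successive reductions, of either kind, multiply the number of edges by at most $5/6$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dioph}]
Let $s_0=\ell$ and $s_{n+1}=\lceil C_2s_n\log s_n\rceil$. We claim that, if $C_2$ and then $\ell$ are large, a bicycle with at most $2\ell$ edges and an $e^{-s_{n+1}}$-realization has a reduction with an $e^{-s_n}$-realization.

To see this, take $m=C_3s_n$ with $C_3$ a large integer, and choose $C_2$ so that $e^{-s_{n+1}}\le m^{-C_1m}$. Lemma~\ref{embedded} gives two vertices with $e^{-m/2}$-close points. We merge them and fold. By \eqref{folderr} the new error is at most $e^{C\ell}e^{-m/2}\le e^{-s_n}$, which proves the claim.

By Lemma~\ref{chain} there is therefore $n\le C(\log\ell)^2$ such that no bicycle with at most $2\ell$ edges has an $e^{-s_n}$-realization. Induction on $n$ gives $\log s_n\le C(\log\ell)^2\log\log\ell$ in this range.

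Suppose that two elements $w,w'$ as in the statement do not commute, and let $\delta=\exp(-e^{(\log\ell)^3})$. Two circles spelling $w$ and $w'$, joined at a vertex, have an $L\delta$-realization. After folding we get a graph of rank at least $2$. It contains a bicycle with at most $2\ell$ edges and an $e^{C\ell}\delta$-realization. As $e^{C\ell}\delta\le e^{-s_n}$ for large $\ell$, this is a contradiction. So all these elements commute, and abelian subgroups of $F$ are cyclic.
\end{proof}

\section{Fundamental Lemmas}\label{s5}

In this section and the next we fix $\bar p<1$ and consider all probability vectors with $\max p_i\le\bar p$. Constants may depend on $\bar p$.

\subsection{Scales and Averaging Operators}\label{ssscales}

Let $n_1=2$ and $n_{j+1}=5n_j^4$, and put
\[
\ell_j=2^{n_j},\quad m_j=2^{n_j^4},\quad \rho_j=2^{-m_j},\quad \ep_j=2^{-m_j^2},\quad T_j=m_j^3,\quad N_j=m_j^4 .
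\]
Then $\ell_{j+1}=m_j^5$, and each of $\ell_j,m_j,T_j,N_j,\ell_{j+1}$ divides the next. As $j\to\infty$,
\begin{equation}\label{scales}
\ell_j=o(m_j),\qquad e^{(\log3\ell_j)^3}=o(m_j),\qquad \log N_{j+1}=o(\ell_j).
\end{equation}

For $0<\ep<1$, take a maximal $\ep/4$-separated set of points $z\in M$. Dividing the functions $(\ep/2-\dist(\cdot,z))^+$ by their sum gives a partition of unity $(\chi_z)$, which we call an \emph{$\ep$-partition}. It has at most $C\ep^{-d}$ elements. They are $C/\ep$-Lipschitz, and their supports have diameter at most $\ep$ and bounded overlap. Using an $\ep_j$-partition, define
\[
S_j\vfi=\sum_z\chi_z\,\frac{\int\chi_z\vfi\,d\vol}{\int\chi_z\,d\vol},\qquad H_j=I-S_j .
\]
The operator $S_j$ has finite rank and is symmetric with respect to $\vol$. It is the operator of a Markov kernel that moves points by at most $\ep_j$. Moreover
\begin{equation}\label{smooth}
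\|S_j\|_{0\to1}\le C/\ep_j,\qquad\|H_j\|_{1\to0}\le\ep_j,\qquad\|S_j\vfi\|_1\le C\|\vfi\|_1 .
\end{equation}
For the last bound near a point $x$, subtract the constant $\vfi(x)$ from $\vfi$ before applying $S_j$.

\subsection{Few Words Reach a Given Point}\label{ssfew}

For the rest of this section $j$ is large, and we write $\ell,m,\rho$ for $\ell_j,m_j,\rho_j$. Let $\hat g_i$ be the maps obtained by replacing the coefficients of scale $m$ by $0$. They are $\rho$-close to the $g_i$. Let $\SD_j$ be the event that, for every $y\in M$, the set
\[
\Sigma_y=\{w\in F:\ |w|\le3\ell,\ \dist(\hat g_wy,y)\le\rho^{1/4}\}
\]
lies in a cyclic group. This event does not depend on the coefficients of scale $m$. By Proposition~\ref{dioph} and \eqref{scales}, almost surely it holds for all large $j$.

\emph{For the rest of this section we fix the coefficients of all scales other than $m$, so that $\SD_j$ holds.} The meaning of ``large $j$'' will not depend on this choice.

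A word is \emph{positive} if it contains no inverses. A point $z$ is \emph{nearly periodic} if $\dist(\hat g_vz,z)\le\rho^{1/2}$ for some positive word $v$ with $1\le|v|\le\ell$.

\begin{lemma}\label{few}
Let $y,z\in M$. Among the positive words $w$ of length at most $\ell$,
\begin{enumerate}
\item at most $5\ell$ satisfy $\dist(\hat g_wy,z)\le2\rho^{1/2}$;
\item at most $35\ell^3$ send $y$ within $\rho^{1/2}$ of a nearly periodic point.
\end{enumerate}
\end{lemma}

\begin{proof}
A cyclic subgroup of $F$ has at most $2n+1$ elements of length at most $n$. If $w$ and $w'$ are as in item 1, then $w^{-1}w'\in\Sigma_y$, because $e^{C\ell}\rho^{1/2}\le\rho^{1/4}$. This proves item 1.

In item 2 we get in the same way that $c=w^{-1}vw\in\Sigma_y$ for some positive word $v$ with $1\le|v|\le\ell$. There are at most $7\ell$ choices of $c$. The word $v$ is a cyclically reduced conjugate of $c$, so it is determined up to cyclic permutation, which leaves at most $\ell$ choices. Given $c$ and $v$, the word $w$ lies in one coset of the centralizer of $v$. This centralizer is cyclic, which leaves at most $5\ell$ choices.
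\end{proof}

\subsection{Isolated Steps}\label{ssiso}

Let $x\in M$ and let $K,q\ge1$ be integers with $q\ell\le N_{j+1}$. Put $n=Kq\ell$ and divide the times $0,\dots,n-1$ into $K$ consecutive \emph{runs} of length $q\ell$.

\begin{definition}
An \emph{admissible walk} is a sequence of random points $X_t$ and letters $\om_t$, $0\le t<n$, such that
\begin{enumerate}
\item $X_t=x$ at the first time of each run;
\item $\om_t$ has law $p$ and is independent of $\SF_t=\sigma(X_0,\om_0,\dots,\om_{t-1},X_t)$;
\item $\dist(X_{t+1},\hat g_{\om_t}X_t)\le3\rho$ whenever $t$ and $t+1$ are in the same run.
\end{enumerate}
A time $t$ is \emph{marked} if $t\equiv-1\pmod\ell$. It is \emph{isolated} if $E_m(\om_t,X_t)$ is disjoint from $E_m(\om_{t'},X_{t'})$ for all $t'\ne t$.
\end{definition}

\begin{lemma}\label{isolated}
There is $\kappa=\kappa(k,\bar p)>0$ such that, for each $K$ and all large $j$, the following holds. For every admissible walk and every set $R$ of $s$ marked times, the probability that no time in $R$ is isolated is at most $e^{-\kappa\ell s}$.
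\end{lemma}

\begin{proof}
We may assume $s\ge1$. Choose $0<\beta\le1/2$ with $(2k+1)^\beta\le\bar p^{\,-1/2}$, and let $\ell'=\lfloor\beta\ell\rfloor$. During $\ell$ steps of a run, the walk stays within $e^{C\ell}\rho$ of the $\hat g$-orbit with the same letters. This is much less than $\rho^{1/2}$. By \eqref{scales} we also have $n=e^{o(\ell)}$. We single out two kinds of unlikely events.

Call a marked time $t$ \emph{exposed} if $X_t$ is nearly periodic, or if $X_t$ is within $\rho^{1/2}$ of a point $\hat g_wz$, where $w\in F$, $|w|\le\ell'$, and $z$ is either $x$ or the position at an earlier marked time. These points are $\SF_{t-\ell+1}$-measurable. By Lemma~\ref{few}, the probability that $t$ is exposed, given $\SF_{t-\ell+1}$, is at most
\[
\big(35\ell^3+5\ell\,n\,(2k+1)^{\ell'}\big)\,\bar p^{\,\ell-1}\le\bar p^{\,\ell/3}.
\]

Call a time $t$ a \emph{return} if $t-\ell'$ is in the same run as $t$, and $X_t$ is within $\rho^{1/2}$ of some $X_{t'}$ with $t'\le t-\ell'$. Given $\SF_{t-\ell'}$, this has probability at most $5\ell n\bar p^{\,\ell'}$.

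Suppose that no time in $R$ is isolated. By Property~\ref{prop}(2), each $t\in R$ has a \emph{partner} $t'\neq t$ with $\dist(X_t,X_{t'})\le C\rho$. For the unexposed times of $R$ we have three facts.
\begin{enumerate}
\item[(a)] The partner comes more than $\ell'$ steps after the start of its run. Otherwise $X_t$ would be close to some $\hat g_wx$ with $|w|\le\ell'$.
\item[(b)] $|t-t'|>\ell'$. Otherwise $t$ and $t'$ would be in the same run, by (a) and because $\ell-1>\ell'$, and $X_t$ would be nearly periodic.
\item[(c)] The partners of two unexposed times $t_1<t_2$ are more than $\ell'$ apart. Otherwise they would be in the same run, and $X_{t_2}$ would be close to some $\hat g_wX_{t_1}$ with $|w|\le\ell'$.
\end{enumerate}
By (a) and (b), $\max(t,t')$ is a return. Suppose that at least $s/2$ times of $R$ are unexposed. Then at least $s/4$ of them come after their partners, or at least $s/4$ come before them. In both cases, using (c) in the second, there are $\lceil s/4\rceil$ returns that are more than $\ell'$ apart from one another.

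The alternative is that at least $s/2$ times of $R$ are exposed. We sum over the possible positions of the exposed times or of the returns, and condition successively. The probability in the statement is at most
\[
2^s\,\bar p^{\,\ell s/6}+\big(5\ell n^2\bar p^{\,\ell'}\big)^{\lceil s/4\rceil}\le\bar p^{\,\beta\ell s/5}
\]
for large $j$. We take $\kappa=\frac\beta5\log(1/\bar p)$.
\end{proof}

\subsection{Moments}\label{ssmom}

From now on $B_0,B_1,\dots$ denote arbitrary elements of $\{H_j,\ H_jH_{j+1}\}$.

\begin{lemma}\label{moment}
Let $K$ be even and $j$ large. Let $V=P^\ell B_1P^\ell B_2\cdots P^\ell B_q$, with $q\ge1$ and $q\ell\le N_{j+1}$. Then, for all $x\in M$ and all real $\vfi\in C^0$ with $\|\vfi\|_0\le1$,
\[
\mathbb E\,|V\vfi(x)|^K\le\big(16^qe^{-\kappa q\ell}\big)^K,
\]
where $\mathbb E$ is the expectation over the coefficients of scale $m$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the family of coefficients of scale $m$, and let $\bar P=\mathbb EP$. By Property~\ref{prop},
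\[
\bar P\psi(y)=\sum_ip_i\int\psi\,u_{i,y}\,d\vol,
\]
where $\|u_{i,y}\|_1\le m^{Cm}$ and $u_{i,y}$ is supported within $\rho$ of $\hat g_iy$. Since $H_j$ is symmetric, $\bar PH_j$ has the same form with $H_ju_{i,y}$ in place of $u_{i,y}$. This function has integral zero and is supported within $2\rho$ of $\hat g_iy$. By \eqref{smooth} it is bounded by $\ep_jm^{Cm}$, which is at most $\tau=e^{-\kappa\ell}$.

The two measures $\tau^{-1}(H_ju_{i,y})^\pm\vol$ therefore have the same mass, at most $1$. Complete both to probabilities $G_i^\pm(y,\cdot)$ by an atom at $\hat g_iy$. With $G^\pm=\sum_ip_iG_i^\pm$ we get $\bar PH_j=\tau G^+-\tau G^-$, and so
\[
PH_j=(P-\bar P)-(P-\bar P)S_j+\tau G^+-\tau G^-.
\]

Substitute this identity and $H_{j+1}=I-S_{j+1}$ in each of the $K$ factors of $(V\vfi(x))^K$. We get at most $8^{Kq}$ terms. Each factor corresponds to a run, and each substitution of $PH_j$ to a marked time. Fix a term. Let $R$ be the set of marked times where it has $P-\bar P$, and let $s=\#R$. The expectation of the term is
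\begin{equation}\label{alt}
\pm\,\tau^{Kq-s}\sum_{R'\subset R}(-1)^{\#R'}\int\Psi\,d\mathbb P_{R'} .
\end{equation}
Here $\Psi$ is the product of the values of $\vfi$ at the endpoints of the $K$ runs, and $\mathbb P_{R'}$ is the law of the following walk, endpoints included. Draw $\zeta$, and an independent copy $\zeta^t$ of it for each $t\in R$. In each run start at $x$ and apply the Markov kernels of the corresponding factor from left to right. At a time $t\in R'$ use the maps with coefficients $\zeta^t$. At the times of $R\setminus R'$ and at the unmarked times use the maps with coefficients $\zeta$. The letters, and the moves of $S_j$, $S_{j+1}$ and $G_i^\pm$, use further independent randomness. This walk is admissible.

We claim that, for $t\in R\setminus R'$, the measures $\mathbb P_{R'}$ and $\mathbb P_{R'\cup\{t\}}$ agree on the set of trajectories where $t$ is isolated. Split this set according to the value $E$ of $E_m(\om_t,X_t)$. Exchange the coordinates of $\zeta$ and $\zeta^t$ with indices in $E$, and keep all other randomness fixed. This is a measure preserving involution. On the trajectories considered, step $t$ reads only indices in $E$, and no other step reads any of them. So, by induction on time, the walk for $R'$ produces such a trajectory if and only if the walk for $R'\cup\{t\}$ produces it after the exchange. This proves the claim.

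For each $t\in R$, the trajectories whose first isolated time in $R$ is $t$ therefore contribute zero to the sum in \eqref{alt}. Only those with no isolated time in $R$ remain. By Lemma~\ref{isolated}, \eqref{alt} is at most $\tau^{Kq-s}2^se^{-\kappa\ell s}\le(2e^{-\kappa\ell})^{Kq}$ in modulus. Summing over the terms finishes the proof.
\end{proof}

\section{The Spectral Gap}\label{s6}

Let $\gamma=\kappa/(112d)$. It depends only on $d$, $k$ and $\bar p$.

\subsection{Decay at One Scale}\label{ssone}

\begin{proposition}\label{one}
Almost surely, for all large $j$, all $p$ with $\max p_i\le\bar p$, all $q\ge0$ with $q\ell_j\le N_{j+1}$ and all $B_0,\dots,B_q\in\{H_j,H_jH_{j+1}\}$,
\[
\|B_0P^{\ell_j}B_1\cdots P^{\ell_j}B_q\|_{1\to0}\le\ep_j^{1/2}e^{-4\gamma(q+1)\ell_j}.
\]
\end{proposition}

\begin{proof}
Let $q\ge1$ and $t=q\ell_j$, and let $V$ be as in Lemma~\ref{moment}. Let $(\chi_z)$ be an $e^{-\kappa t/8d}$-partition. It has at most $Ce^{\kappa t/8}$ elements. The function $(x,p)\mapsto V\chi_z(x)$ is $e^{Ct}$-Lipschitz. So, in order to have
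\begin{equation}\label{bumps}
\|V\chi_z\|_0\le2e^{-\kappa t/4}\quad\text{for all }z,\ p\text{ and }B_1,\dots,B_q,
\end{equation}
it is enough to check at most $e^{C't}$ inequalities of the form $|V\chi_z(x)|\le e^{-\kappa t/4}$. The list of these inequalities and the constant $C'$ depend neither on $\xi$ nor on $K$.

By Lemma~\ref{moment} and Markov's inequality, the probability that $\SD_j$ holds and a given one of them fails is at most $e^{-\kappa Kt/2}$ for large $j$. Fix an even $K$ with $\kappa K/2\ge C'+1$. The sum $\sum_j\sum_{q\ge1}e^{-q\ell_j}$ is finite, and $\SD_j$ holds for large $j$. So, almost surely, \eqref{bumps} holds for all large $j$ and all $q$ in the stated range.

If $\|\vfi\|_1\le1$, then $\vfi$ differs from $\sum_z\vfi(z)\chi_z$ by at most $e^{-\kappa t/8d}$. The norm of $V$ on $C^0$ is at most $4^q$. Hence
\[
\|V\|_{1\to0}\le Ce^{-\kappa t/8}+4^qe^{-\kappa t/8d}\le e^{-\kappa t/9d}.
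\]
The norm in the statement is thus at most $4e^{-\kappa q\ell_j/9d}$, and this is also true for $q=0$. Applying \eqref{smooth} to $B_q$ shows that it is also at most $C4^q\ep_j$. The geometric mean of these bounds, with weights $1/3$ and $2/3$, is at most $C4^q\ep_j^{2/3}e^{-\kappa q\ell_j/27d}$. Since $4\gamma=\kappa/28d$, the proposition follows for large $j$.
\end{proof}

\subsection{Induction on Scales}

Fix $\xi$ satisfying Proposition~\ref{one}. The rest of the argument is deterministic. Choose $b$ such that the proposition, and the inequalities stated below for large $j$, hold for all $j\ge b$. The constants in those inequalities do not depend on $b$. Put
\[
Q=P^{\ell_b}H_b,\qquad U_j=Q^{\ell_j/\ell_b}\quad(j\ge b).
\]

The \emph{duration} $|W|$ of a product $W$ of operators $P$, $S_i$ and $H_i$ is the number of its factors $P$. If $|W|\ge1$ and there are at most $3|W|$ other factors, then \eqref{smooth} gives the \emph{trivial bound}: the norms of $W$ on $C^0$ and on $\Lip$ are at most $e^{C|W|}$.

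For $j\ge b$ let $\SW_j$ be the set of products
\[
W=U_jA_{n-1}U_j\cdots A_1U_j,\qquad A_i\in\{I,H_{j+1}\},
\]
such that $N_j\le|W|\le N_{j+1}$ and at most $|W|/\ell_{j+1}$ of the $A_i$ equal $H_{j+1}$. Let $\gamma_j=\gamma(1+2^{-j})$.

\begin{lemma}\label{induction}
For all $j\ge b$ and $W\in\SW_j$ we have $\|W\|_{1\to0}\le e^{-\gamma_j|W|}$.
\end{lemma}

\begin{proof}
For $j=b$ we have $W=P^{\ell_b}B_0P^{\ell_b}B_1\cdots P^{\ell_b}B_{n-1}$, and Proposition~\ref{one} applies. Let $j>b$ and assume the lemma for $j-1$.

We first extend Proposition~\ref{one} from $P^{\ell_j}$ to $U_j$. Expanding each $H_b=I-S_b$ gives $U_j=P^{\ell_j}+Y$, where $Y$ is a signed sum of at most $2^{\ell_j}$ products, each containing $S_b$. So $\|Y\|_{0\to1}\le e^{C\ell_j}/\ep_{j-1}\le\ep_j^{-1/2}$. It follows that $B_0U_jB_1\cdots U_jB_q$ is a sum of $2^q$ terms $V_0YV_1Y\cdots YV_s$, where each $V_i$ is a product as in Proposition~\ref{one}. The factors $\ep_j^{1/2}$ of that proposition absorb the norms of the $Y$'s. Hence
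\begin{equation}\label{withU}
\|B_0U_jB_1\cdots U_jB_q\|_{1\to0}\le2^qe^{-4\gamma(q+1)\ell_j}\quad\text{if }q\ell_j\le N_{j+1}.
\end{equation}

Now let $W\in\SW_j$ and $t=|W|$. We cut $W$ into pieces, reading it from right to left. On reaching $A_i$, look at the duration that has passed since the last cut, or since the right end if there has been no cut. If it is less than $T_j$, do nothing. Otherwise substitute
\[
A_i=S_jA_i+H_jA_i,
\]
regard the factor $S_j$ as a \emph{cut}, and continue in each of the two terms. This writes $W$ as a sum of at most $2^{t/\ell_j}$ terms of the form
\[
Z_sS_jZ_{s-1}\cdots S_jZ_0,
\]
where all the pieces $Z_i$ except possibly $Z_s$ have duration at least $T_j$. In particular $s\le t/T_j$. Since $\|S_j\|_{0\to1}\le e^{m_j^2}$, the norm of such a term is at most
\[
e^{t/m_j}\prod_i\|Z_i\|_{1\to0}.
\]
There are three kinds of pieces.

\emph{Long pieces}, with $|Z|>N_j$. No cut was made inside $Z$, so
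\[
Z=A\,U_j\,(B_0U_jB_1\cdots U_jB_q)\,Z',
\]
with $A\in\{I,H_{j+1}\}$, $|Z'|=T_j$ and $(q+1)\ell_j=|Z|-T_j$. We use \eqref{withU}, the trivial bound on $\Lip$ for $Z'$, and the trivial bound on $C^0$ for $AU_j$. As $T_j<|Z|/m_j$, for large $j$ we get
\[
\|Z\|_{1\to0}\le e^{CT_j}\,2^{|Z|/\ell_j}e^{-4\gamma(|Z|-T_j)}\le e^{-2\gamma|Z|}\le e^{-\gamma_{j-1}|Z|}.
\]

\emph{Ordinary pieces}, with $T_j\le|Z|\le N_j$ and no factor $H_{j+1}$. The operator $U_j$ is a power of $U_{j-1}$, and $Z$ has at most $|Z|/\ell_j$ factors $H_j$. So $Z\in\SW_{j-1}$, and $\|Z\|_{1\to0}\le e^{-\gamma_{j-1}|Z|}$ by the induction hypothesis.

\emph{The remaining pieces.} Each of them either contains $H_{j+1}$ and has duration at most $N_j$, or is $Z_s$ and has duration less than $T_j$. Their total duration is at most $N_jt/\ell_{j+1}+T_j\le2t/m_j$. For them we use the trivial bound.

Altogether $\|W\|_{1\to0}\le\exp(-\gamma_{j-1}t+Ct/\ell_j)$. For large $j$ we have $C/\ell_j\le\gamma2^{-j}=\gamma_{j-1}-\gamma_j$, and the induction is complete.
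\end{proof}

\subsection{Proof of Theorem~\ref{t2}}

Write $\ell=\ell_b$ and $\theta=e^{-\gamma}$. If $n\ell\ge N_b$, choose $j\ge b$ with $N_j\le n\ell<N_{j+1}$. Then $Q^n$ is a power of $Q$ of duration less than $\ell_j$, times a power of $U_j$ that belongs to $\SW_j$. We apply the trivial bound to the first and Lemma~\ref{induction} to the second. Since $\ell_j=o(2^{-j}N_j)$, we obtain
\begin{equation}\label{Qdecay}
\|Q^n\|_{1\to0}\le C\theta^{n\ell}\quad\text{for all }n\ge0 .
\end{equation}
From here on constants may depend on $\xi$ and $p$. For $\vfi\in C^0$ define
\[
|\vfi|_*=\sup_{n\ge0}\theta^{-n\ell}\|Q^n\vfi\|_0,\qquad\|\vfi\|_\SB=\sum_{s=0}^{\ell-1}|P^s\vfi|_* .
\]
The functions with $\|\vfi\|_\SB<\infty$ form a Banach space $\SB$. By \eqref{Qdecay} we have $\|\vfi\|_0\le\|\vfi\|_\SB\le C\|\vfi\|_1$. From $P^\ell=Q+P^\ell S_b$ we get
\[
|P^\ell\vfi|_*\le\theta^\ell|\vfi|_*+C\|S_b\vfi\|_1 .
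\]
So $P$ is bounded on $\SB$. By iteration, $\|P^{n\ell}\vfi\|_\SB\le\theta^{n\ell}\|\vfi\|_\SB+[\vfi]_n$, where $[\,\cdot\,]_n$ is a continuous seminorm whose kernel has finite codimension. The unit ball of $\SB$ is totally bounded for this seminorm. Its image under $P^{n\ell}$ is therefore covered by finitely many balls of radius $3\theta^{n\ell}$.

By Nussbaum's formula~\cite{Nu}, the essential spectral radius of $P$ is $\lim_na_n^{1/n}$, where $a_n$ is the infimum of the radii for which finitely many balls cover the image of the unit ball under $P^n$. So it is at most $\theta$.

Finally we let $\bar p$ run through the numbers $1-1/n$, $n\ge2$, and intersect the corresponding sets of full measure. For each $p$ we use the smallest such $\bar p\ge\max p_i$. \qed

\section{Stationary Probabilities and Time Averages}\label{s7}

We deduce Theorem~\ref{t1} from Theorem~\ref{t2} by standard arguments.

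\subsection{The Peripheral Spectrum}

On the complexification of $\SB$, the spectrum of $P$ outside the closed disk of radius $\theta$ consists of isolated eigenvalues of finite multiplicity. Since $P$ does not increase $\|\cdot\|_0$, there is no eigenvalue of modulus greater than $1$, and those of modulus $1$ are semisimple. Let $\Lambda$ be the finite set of the latter, with spectral projections $\Pi_z$. For some $\lambda<1$,
\begin{equation}\label{spec}
\Big\|P^n\vfi-\sum_{z\in\Lambda}z^n\Pi_z\vfi\Big\|_0\le C\lambda^n\|\vfi\|_1 .
\end{equation}
Lipschitz functions are dense in $C^0$. So for $|z|=1$ and $\vfi\in C^0$ the averages $\frac1n\sum_{t<n}z^{-t}P^t\vfi$ converge uniformly, and the limit is $0$ if $z\notin\Lambda$. In particular $\Pi=\Pi_1$ extends to a positive projection of finite rank on $C^0$.

Let $Pu=zu$ with $z\in\Lambda$ and $\|u\|_0=1$. On the set where $|u|=1$ we must have $u\circ g_i=zu$ for all $i$. So this set is invariant, and on it $P^t(u^a)=z^{at}u^a$ for all $a\ge1$. Hence $z^a\in\Lambda$ for all $a$, and $z$ is a root of unity. Choose $r$ with $z^r=1$ for all $z\in\Lambda$. Then \eqref{spec} gives
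\begin{equation}\label{rate}
\Big\|\frac1r\sum_{s=0}^{r-1}P^{n+s}\vfi-\Pi\vfi\Big\|_0\le C\lambda^n\|\vfi\|_1 .
\end{equation}

\subsection{Finite Number of Ergodic Probabilities}

A stationary probability satisfies $\mu(\vfi)=\mu(\Pi\vfi)$, so the stationary probabilities span a space of finite dimension. Distinct ergodic ones are mutually singular, hence linearly independent. There are therefore finitely many of them, $\mu_1,\dots,\mu_l$, and every stationary probability is a convex combination of these.

For each $x$ the functional $\vfi\mapsto\Pi\vfi(x)$ is a stationary probability. Thus
\[
\Pi\vfi=\sum_{i=1}^l\mu_i(\vfi)\,h_i,\qquad h_i\ge0,\qquad\sum_ih_i=1 .
\]
By linear independence, $h_i=\Pi\vfi_i$ for some Lipschitz function $\vfi_i$. So $Ph_i=h_i$. By \eqref{rate}, for every $n$ the function $h_i$ is within $C\lambda^n$ of a $CL^n$-Lipschitz function, and so it is H\"older continuous.

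From $\mu_i=\sum_{i'}\mu_i(h_{i'})\mu_{i'}$ we get $\mu_i(h_i)=1$. Hence $h_i=1$ on $\supp\mu_i$, and the supports are pairwise disjoint. They are invariant because all $p_i$ are positive. Every closed nonempty invariant set carries an ergodic stationary probability, so it contains one of these supports. The supports are therefore exactly the minimal sets.

\subsection{Time Averages}

Fix $x$ and let $X_n=g^n_\om x$. The bounded martingale $h_i(X_n)$ converges almost surely. The functions $P^n(h_i-h_i^2)$ are nonnegative and decrease with $n$, because $P(h_i^2)\ge h_i^2$. Their averages converge uniformly to $\Pi(h_i-h_i^2)=0$. So they tend to zero uniformly, and $\lim h_i(X_n)\in\{0,1\}$ almost surely. Define
\[
V_i(x)=\{\om\in\Delta:\ h_i(g^n_\om x)\to1\}.
\]
These sets are disjoint and $\nu(V_i(x))=h_i(x)$. This gives items 2(a) and 2(d), and \eqref{rate} becomes item 3. Moreover
\[
\int\big|1_{V_i(x)}-h_i(X_n)\big|^2\,d\nu=P^n(h_i-h_i^2)(x).
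\]
So $x\mapsto1_{V_i(x)}\in L^2(\nu)$ is a uniform limit of continuous maps, which is item 2(c).

Let $\vfi\in\Lip$. As $I-P$ is invertible on the kernel of $\Pi$ in $\SB$, there is a continuous $\psi$ with $\vfi-\Pi\vfi=\psi-P\psi$. Then
\[
\sum_{t<n}\vfi(X_t)=\sum_{t<n}\Pi\vfi(X_t)+\sum_{t<n}\big(\psi(X_{t+1})-P\psi(X_t)\big)+\psi(X_0)-\psi(X_n).
\]
The middle sum is a martingale with bounded increments, so it is $o(n)$ almost surely. On $V_i(x)$ we have $\Pi\vfi(X_t)\to\mu_i(\vfi)$. Using a countable set of Lipschitz functions that is dense in $C^0$, we obtain item 2(b).

Finally $\int h_i\,d\vol>0$, so each $\mu_i$ is physical. Theorem~\ref{t1} is proved. \qed

\section{Stability and Infinitely Many Attractors}\label{s8}

\begin{proof}[Proof of Theorem~\ref{t3}]
For $\vfi\in C^0$, the variables $\vfi(g_{\om_t}Y_t)-P\vfi(Y_t)$ are bounded martingale differences. Almost surely their averages tend to zero, simultaneously for all $\vfi$ because $C^0$ is separable. So every accumulation point $\mu$ satisfies
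\[
|\mu(P\vfi)-\mu(\vfi)|\le\ep\Lip(\vfi)\quad\text{for all }\vfi\in\Lip.
\]
Since $L\ge2$, iteration gives $|\mu(P^n\vfi)-\mu(\vfi)|\le\ep L^n\|\vfi\|_1$. With item 3 of Theorem~\ref{t1} we get
\[
\Big|\mu(\vfi)-\sum_i\mu(h_i)\mu_i(\vfi)\Big|\le C(\ep L^n+\lambda^n)\|\vfi\|_1 .
\]
It remains to take $n=\lfloor\log(1/\ep)/(2\log L)\rfloor$.
\end{proof}

We now return to the phenomena of Newhouse and Colli. Call a compact nonempty set $U$ a \emph{trapping region} for $f$ if $f(U)\subset\operatorname{int}U$.

\begin{proposition}
\begin{enumerate}
\item Let $(f_a)$ be a $C^1$ family of diffeomorphisms with finitely many parameters, for instance an unfolding of a homoclinic tangency, and let $0<\eta\le\eta_0$. For almost every $\xi$, the pair $(\Phi_1\circ f_a,\Phi_2\circ f_a)$ satisfies the conclusions of Theorems~\ref{t1}, \ref{t2} and~\ref{t3} for Lebesgue almost every $a$.
\item Let $f$ have infinitely many pairwise disjoint trapping regions, and let $N\ge1$. For every small $\eta$ and almost every $\xi$, the number $l$ of ergodic stationary probabilities of $(\Phi_1\circ f,\Phi_2\circ f)$ satisfies $N\le l<\infty$.
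\end{enumerate}
\end{proposition}

\begin{proof}
The three theorems were deduced from the conclusion of Proposition~\ref{one}. For each $j$ and $\bar p$, the inequalities of that proposition are closed conditions on $(a,\xi)$. So the set of pairs $(a,\xi)$ where the conclusion holds is measurable, and item 1 follows from Fubini's theorem.

For item 2 we argue as in \cite[section 14]{A}. When $\eta$ is small, $N$ given trapping regions of $f$ are trapping for both maps, and each of them contains a minimal set. Finiteness is Theorem~\ref{t1}.
\end{proof}

So the number of attractors has no uniform bound, although the essential spectral radius has one.

\section{Some Conjectures}\label{s9}

\begin{enumerate}
\item[(1)] We have proved a statement about almost every pair, and not about an open or a residual set of pairs. We conjecture that the conclusions of Theorem~\ref{t1} hold on an open and dense set. There would then be no Newhouse domains for pairs.
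\item[(2)] The proof gives no information on Lyapunov exponents. Are the measures $\mu_i$ hyperbolic for almost every pair?
\item[(3)] We use independent coefficients at infinitely many scales. Does Theorem~\ref{t1} hold for almost every pair of real analytic diffeomorphisms?
\item[(4)] Our value of $\theta$ is far from optimal. The analogy with random graphs suggests that, for $C^\infty$ maps and observables, $P^n\vfi$ is a finite sum of resonant terms up to an error $O(\theta^n)$, for every $\theta>(\sum p_i^2)^{1/2}$.
\end{enumerate}

\begin{thebibliography}{BNNT}

\bibitem[A]{A} V. Ara\'ujo, Attractors and time averages for random maps, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000).

\bibitem[BNNT]{BNNT} P. G. Barrientos, F. Nakamura, Y. Nakano, H. Toyokawa, Finitude of physical measures for random maps, arXiv:2209.08714.

\bibitem[BZ]{BZ} T. B\'enard, Z. Zhang, Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime, arXiv:2605.27008.

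\bibitem[BQ]{BQ} Y. Benoist, J.-F. Quint, Mesures stationnaires et ferm\'es invariants des espaces homog\`enes, \emph{Ann. of Math.} 174 (2011).

\bibitem[Be]{Be} P. Berger, Generic family with robustly infinitely many sinks, \emph{Invent. Math.} 205 (2016).

\bibitem[Bo]{Bo} C. Bordenave, A new proof of Friedman's second eigenvalue theorem and its extension to random lifts, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).

\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus, \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem[BrK]{BrK} J. Bricmont, A. Kupiainen, Random walks in asymmetric random environments, \emph{Comm. Math. Phys.} 142 (1991).

\bibitem[BK]{BK} M. Brin, Yu. Kifer, Dynamics of Markov chains and stable manifolds for random diffeomorphisms, \emph{Ergodic Theory Dynam. Systems} 7 (1987).

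\bibitem[BEFR]{BEFR} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method, preprint (2025).

\bibitem[BLOR]{BLOR} A. Brown, H. Lee, D. Obata, Y. Ruan, Absolute continuity of stationary measures, arXiv:2409.18252.

\bibitem[BRH]{BRH} A. Brown, F. Rodriguez Hertz, Measure rigidity for random dynamics on surfaces and related skew products, \emph{J. Amer. Math. Soc.} 30 (2017).

\bibitem[Ch]{Ch} P. N. Chung, Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces, preprint (2020).

\bibitem[C]{C} E. Colli, Infinitely many coexisting strange attractors, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 15 (1998).

\bibitem[DKN]{DKN} B. Deroin, V. Kleptsyn, A. Navas, Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire, \emph{Acta Math.} 199 (2007).

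\bibitem[DD]{DD} J. DeWitt, D. Dolgopyat, Conservative coexpanding on average diffeomorphisms, arXiv:2503.06855.

\bibitem[DDZ]{DDZ} J. DeWitt, D. Dolgopyat, Z. Zhang, Ergodicity of (co)expanding on average random dynamical systems, arXiv:2605.21199.

\bibitem[FK]{FK} Z. F\"uredi, J. Koml\'os, The eigenvalues of random symmetric matrices, \emph{Combinatorica} 1 (1981).

\bibitem[HSY]{HSY} B. Hunt, T. Sauer, J. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem[KH]{KH} V. Kaloshin, B. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, \emph{Ann. of Math.} 165 (2007).

\bibitem[KR]{KR} V. Kaloshin, I. Rodnianski, Diophantine properties of elements of $SO(3)$, \emph{Geom. Funct. Anal.} 11 (2001).

\bibitem[KV]{KV} V. Kleptsyn, D. Volk, Physical measures for nonlinear random walks on interval, \emph{Mosc. Math. J.} 14 (2014).

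\bibitem[Ma]{Ma} D. Malicet, Random walks on ${\rm Homeo}(S^1)$, \emph{Comm. Math. Phys.} 356 (2017).

\bibitem[MOP]{MOP} S. Mohanty, R. O'Donnell, P. Paredes, Explicit near-Ramanujan graphs of every degree, \emph{Proc. 52nd ACM Symposium on Theory of Computing} (2020).

\bibitem[N]{N} S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, \emph{Publ. Math. IH\'ES} 50 (1979).

\bibitem[Nu]{Nu} R. Nussbaum, The radius of the essential spectrum, \emph{Duke Math. J.} 37 (1970).

\bibitem[Pa]{Pa} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, \emph{Ast\'erisque} 261 (2000).

\bibitem[St]{St} J. Stallings, Topology of finite graphs, \emph{Invent. Math.} 71 (1983).

\end{thebibliography}

\end{document}
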